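\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\conv}{\operatorname{conv}}

\numberwithin{equation}{section}

\begin{document}
\title[Renormings of spaces with the Radon-Nikod\'ym property]
{On strictly convex renormings of Banach spaces with the Radon-Nikod\'ym property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
With a family $\A$ of sets we associate a Banach space $X(\A)$ in which a
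$\Delta$-system of members of $\A$ converges weakly to its root whenever the root
belongs to $\A$. We apply these spaces to the old problem of whether every Banach space
with the Radon-Nikod\'ym property has an equivalent locally uniformly rotund norm.
This is known to hold for dual spaces, by a theorem of M. Fabian and G. Godefroy,
and for spaces of countable dentability index, by a theorem of G. Lancien.

We solve the problem in the negative. We construct in ZFC a Banach space of density
continuum which has the Radon-Nikod\'ym property, and on which no equivalent norm is
strictly convex and no equivalent norm has the Kadec-Klee property. In particular,
this space has no Markushevich basis and admits no bounded linear injection into
any $c_0(\Gamma)$.
\end{abstract}

\maketitle

\section{Introduction}

The Radon-Nikod\'ym property (RNP) of a Banach space is defined by means of vector
measures, but it is known to be a geometric property. It holds exactly when every
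bounded closed convex set is the closed convex hull of its strongly exposed points
(\cite{phelps}). So the unit ball of any equivalent norm on such a space has many
denting points. On the other hand, S. Troyanski proved in \cite{troyanski} that a
Banach space has an equivalent locally uniformly rotund (LUR) norm if and only if it
has an equivalent norm for which all points of the unit sphere are denting. This is
the background of a long-standing problem of renorming theory (see
\cite[Chapter 6]{MOTV}): does every Banach space with the RNP have an equivalent LUR
norm? As far as we know, it has also been open whether such a space must have an
equivalent strictly convex norm, or an equivalent Kadec norm.

The answer is positive for all separable spaces and all weakly compactly generated
spaces (see \cite{DGZ}). It is positive for dual spaces with the RNP, as proved by
M. Fabian and G. Godefroy (\cite{FG}), and for Banach lattices with the RNP, by a
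theorem of W. Davis, N. Ghoussoub and J. Lindenstrauss (\cite{DGL}). G. Lancien
obtained an LUR norm whenever the dentability index of the space is countable
(\cite{lancien}). In the opposite direction, A. Plichko and D. Yost found a space
with the RNP which fails the separable complementation property (\cite{PY}), so the
usual methods based on projections do not apply in general. The classical spaces
without strictly convex renormings are $\ell_\infty(\Gamma)$ for uncountable $\Gamma$
(\cite{day}), $\ell_\infty/c_0$ (\cite{bourgain}) and certain tree spaces of R. Haydon
(\cite{haydon90, haydon99}). Recently T. Manev, D. Sobota and L. Zdomskyy gave a
consistent example of a $C(K)$ of density less than continuum with no strictly convex
and no Kadec-Klee renorming (\cite{MSZ}). All these spaces contain $c_0$, and so they
fail the RNP.

We use the following notions. A norm is {\sl strictly convex} if its unit sphere
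contains no nondegenerate segment. It is {\sl Kadec} if the weak and the norm
topologies agree on the unit sphere, and {\sl Kadec-Klee} if these two topologies on
the sphere have the same convergent sequences. It is {\sl LUR} if
$\|x_n\|=\|x\|=1$ and $\|x_n+x\|\to 2$ imply $\|x_n-x\|\to 0$. An LUR norm has all
three preceding properties. Our main result needs no additional set-theoretic
assumptions.

\begin{theorem}\label{main}
There is a Banach space $X$ of density $2^\omega$ with the Radon-Nikod\'ym property
such that the unit sphere of every equivalent norm on $X$ contains
\begin{enumerate}
\item a nonseparable convex set,
\item a sequence which converges weakly, but not in norm, to a point of this sphere.
\end{enumerate}
Consequently, no equivalent norm on $X$ is strictly convex, Kadec-Klee, Kadec or LUR.
\end{theorem}
\begin{proof}
Let $\A$ be the family of Proposition \ref{family} and let $X=X(\A)$ (see Definition
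\ref{space}). As $\A$ is Noetherian and locally laminar, $X$ has the RNP by
Proposition \ref{rnp}. The vectors $\delta_A$ for $A\in\A$ are linearly dense in $X$
and $1$-separated by Lemma \ref{basic}, so the density of $X$ is $|\A|=2^\omega$.
Items (1) and (2) are obtained by normalizing the vectors given by Proposition
\ref{flat}.
\end{proof}

\begin{corollary}
There is a Banach space with the RNP which admits no bounded linear injection into a
strictly convex Banach space. In particular it admits no such injection into any
$c_0(\Gamma)$, and it has no Markushevich basis.
\end{corollary}
\begin{proof}
If $T$ were such an injection defined on the space of Theorem \ref{main}, then
$\|x\|+\|Tx\|$ would be an equivalent strictly convex norm. Each $c_0(\Gamma)$ has a
strictly convex renorming (\cite{day}), and the normalized functionals of a
Markushevich basis define an injection into some $c_0(\Gamma)$.
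\end{proof}

Our starting point is the method of L. Candido and P. Koszmider
(\cite[Section 3]{CK}), which develops a construction from \cite{KZ}. They put new
points on top of countable disjoint families of sets constructed earlier. The families
are supplied by Ostaszewski's principle $\clubsuit$. The effect is that uncountable
$\Delta$-systems of tuples have cluster points of a prescribed pattern when the
pattern has at most a fixed number of blocks, while this fails for one more block.
In \cite{CK} this threshold decides which of the spaces $C(K^n)$ contain complemented
copies of $c_0(\omega_1)$.

We build a threshold of this kind into the weak topology of a Banach space. Our new
points are also put on top of countable disjoint families. A $\Delta$-system whose
root is a single member of our family converges to the root, and this rules out good
norms. A $\Delta$-system whose root is made of two or more disjoint members has no
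cluster point at all, and this leaves room for the RNP. In place of guessing the
countable families, we use all of them. The relevant notions are as follows.

\begin{definition}\label{families}
A \emph{family} is a set $\A$ of sets with $\emptyset\in\A$. We put
$\A^+=\A\setminus\{\emptyset\}$. A finite or infinite sequence $(A_i)$ is a
\emph{$\Delta$-system over $A$} if $A\subsetneq A_i$ for all $i$ and $A_i\cap A_j=A$
for $i\neq j$. Sequences with one term are allowed. A family $\A$ is called
\begin{enumerate}
\item \emph{Noetherian} if it contains no infinite sequence
$A_1\subsetneq A_2\subsetneq\ldots$,
\item \emph{locally laminar} if any two members of $\A$ which are included in a common
member of $\A$ are disjoint or comparable under inclusion.
\end{enumerate}
\end{definition}

\begin{definition}\label{space}
For a family $\A$ let $c_{00}(\A)$ be the vector space with a Hamel basis
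$(\delta_A)_{A\in\A^+}$, and put $\delta_\emptyset=0$. A \emph{molecule} is a vector
$$\sum_{i=1}^m a_i(\delta_{A_i}-\delta_A),$$
where $A,A_1,\ldots,A_m\in\A$, the sequence $(A_i)_{i\leq m}$ is a $\Delta$-system
over $A$, and $\sum_i a_i^2\leq 1$. For $x\in c_{00}(\A)$ let $\|x\|$ be the infimum
of $\sum_k t_k$ over all representations of $x$ as a finite sum $\sum_k t_kw_k$ with
$t_k\geq 0$ and molecules $w_k$. The completion of $c_{00}(\A)$ in this norm is
denoted by $X(\A)$.
\end{definition}

At the beginning of Section 2 we check that this is indeed a norm. The general facts
about these spaces are collected in the next theorem.

\begin{theorem}\label{general}
Let $\A$ be a locally laminar family.
\begin{enumerate}
\item Suppose that $(B_n)_{n\in\N}\subseteq\A$ is a $\Delta$-system over a set $R$.
If $R\in\A$, then $(\delta_{B_n})$ converges weakly to $\delta_R$. If $R\notin\A$,
then $(\delta_{B_n})$ is equivalent to the unit vector basis of $\ell_1$.
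\item If $\A$ is Noetherian, then $X(\A)$ has the RNP.
\end{enumerate}
\end{theorem}
\begin{proof}
Item (1) follows from Lemma \ref{weak} and Proposition \ref{ellone}. Item (2) is
Proposition \ref{rnp}.
\end{proof}

Several other known ideas enter the proofs. Making the infimum of a norm stable along
a countably closed ordering goes back to M. Day (\cite{day}), and we use it in a form
close to Haydon's (\cite{haydon90, haydon99}). In Section 4 we explain why his trees
have to be replaced by a different structure. The quadratic estimate in Definition
\ref{space} is in the spirit of the James tree space (\cite{james}). The gliding hump
argument of Lemma \ref{threads} resembles those of N. Kalton for Lipschitz-free spaces
(\cite{kalton}). The last step of the proof of Proposition \ref{rnp} is the classical
argument of N. Dunford for boundedly complete bases (see \cite[Chapter III]{DU}).

Under the continuum hypothesis our space has density $\omega_1$. We do not know
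whether an example of density $\omega_1$ exists in ZFC, or under $\clubsuit$ alone.

All Banach spaces are real, and countable sets may be finite or empty. We write
$f\vee g$ and $f\wedge g$ for the pointwise maximum and minimum, and $\chi_U$ for the
characteristic function of $U$. We need the following facts, all of which can be found
in \cite[Chapters III and V]{DU}. A Banach space $Y$ has the RNP if and only if every
bounded linear operator $T:L_1[0,1]\to Y$ is representable, that is,
$Tv=\int v(t)\phi(t)\,dt$ for a bounded strongly measurable $\phi:[0,1]\to Y$. Such a
$\phi$ is unique up to a null set and satisfies $\|\phi(t)\|\leq\|T\|$ almost
everywhere. The RNP is preserved by isomorphisms, closed subspaces and finite direct
sums. A space has the RNP if all its closed separable subspaces do.

\section{$\Delta$-systems, locally laminar families and the RNP}

Let $\A$ be a family and write $X=X(\A)$. Each $\delta_A$ for $A\in\A^+$ is a
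molecule, since $(A)$ is a $\Delta$-system over $\emptyset$. So Definition \ref{space}
gives a seminorm on $c_{00}(\A)$ with $\|\delta_A\|\leq 1$. We identify linear
functionals on $c_{00}(\A)$ with functions $f:\A\to\R$ such that $f(\emptyset)=0$,
writing $f(A)=f(\delta_A)$. The norm of $f$ is its supremum over the molecules,
that is,
\begin{equation}\label{dualnorm}
\|f\|=\sup\Big(\sum_{i=1}^m|f(A_i)-f(A)|^2\Big)^{1/2},
\end{equation}
where the supremum is taken over all $A\in\A$ and all finite $\Delta$-systems
$(A_i)_{i\leq m}\subseteq\A$ over $A$.

For $B\in\A$ put $[B]=\{A\in\A: B\subseteq A\}$. Observe that
\begin{equation}\label{onepetal}
\text{if $(A_i)$ is a $\Delta$-system over $A\notin[B]$, then at most one $A_i$ is in $[B]$.}
\end{equation}
If $A\in[B]$, then all $A_i$ are in $[B]$. Hence $\|\chi_{[B]}\|=1$ for $B\in\A^+$.
If $x\in c_{00}(\A)$ is nonzero and $B$ is maximal under inclusion in its support, then
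$\chi_{[B]}(x)\neq0$. So our seminorm is a norm, and $X^*$ consists of all $f$ as
above for which \eqref{dualnorm} is finite.

\begin{lemma}\label{basic}
Let $f,g\in X^*$ and $B\in\A^+$.
\begin{enumerate}
\item $|f(B)|\leq\|f\|$ and $\|f\chi_{[B]}\|\leq\|f\|$.
\item Both $\|f\vee g\|^2$ and $\|f\wedge g\|^2$ are at most $\|f\|^2+\|g\|^2$. In
particular, the positive and negative parts of $f$ have norms at most $\|f\|$.
\item $\|\delta_A-\delta_{A'}\|\geq1$ for distinct $A,A'\in\A$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first inequality of (1) holds because $\|\delta_B\|\leq1$. For the second one,
take a $\Delta$-system over $A\in\A$. If $A\in[B]$, the sums in \eqref{dualnorm} for
$f\chi_{[B]}$ and for $f$ are equal. Otherwise, by \eqref{onepetal}, the sum for
$f\chi_{[B]}$ has at most one nonzero term, which is at most $\|f\|^2$.

Item (2) follows from the inequality
$|a\vee b-a'\vee b'|\leq\max(|a-a'|,|b-b'|)$ for real numbers and its analogue for
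minima. In (3) we may assume that $A\not\subseteq A'$, and then
$\chi_{[A]}(\delta_A-\delta_{A'})=1$.
\end{proof}

\begin{lemma}\label{weak}
Let $A\in\A$ and let $\F_n\subseteq\A$ be finite and nonempty for $n\in\N$. Suppose
that every sequence $(B_n)$ with $B_n\in\F_n$ is a $\Delta$-system over $A$. If
$y_n\in\conv\{\delta_B:B\in\F_n\}$, then $(y_n)$ converges weakly to $\delta_A$.
\end{lemma}
\begin{proof}
Given $f\in X^*$, choose $B_n\in\F_n$ for which $|f(B_n)-f(A)|$ is largest. Then
$$\sum_n|f(y_n)-f(A)|^2\leq\sum_n|f(B_n)-f(A)|^2\leq\|f\|^2,$$
and so $f(y_n)\to f(A)$.
\end{proof}

In the proof of the RNP, local laminarity is used only through the next lemma.

\begin{lemma}\label{norming}
Suppose that $\A$ is locally laminar, $f\in X^*$ and $\F\subseteq\A$ is finite. There
is $g\in X^*$ such that $\|g\|\leq4\|f\|$, $g=f$ on $\F$, and $g$ vanishes outside a
finite union of sets $[B]$ with $f(B)\neq0$.
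\end{lemma}
\begin{proof}
We prove the lemma for $f\geq0$ with the constant $\sqrt3$. This suffices, because we
can then treat the positive and negative parts separately and $2\sqrt3<4$.

Let $\G$ be the finite set of those members of $\A$ which are intersections of
nonempty subfamilies of $\F$. Then $\F\subseteq\G$, and if $B,B'\in\G$ and
$B\cap B'\in\A$, then $B\cap B'\in\G$. For $A\in\A$ define
$$h(A)=\max\big(\{0\}\cup\{f(B):B\in\G,\ B\subseteq A\}\big).$$
The function $h$ is nonnegative and monotone with respect to inclusion. It satisfies
$h(\emptyset)=0$ and $h\geq f$ on $\G$, and it vanishes outside
$\bigcup\{[B]:B\in\G,\ f(B)\neq0\}$.

We show that $\|h\|^2\leq2\|f\|^2$. Let $(A_i)_{i\leq m}\subseteq\A$ be a
$\Delta$-system over $A\in\A$ and let $I=\{i:h(A_i)>h(A)\}$. For $i\in I$ choose
$B_i\in\G$ with $B_i\subseteq A_i$ and $f(B_i)=h(A_i)$. Then $B_i\not\subseteq A$.
Both $A$ and $B_i$ are included in $A_i$, so $B_i\cap A=\emptyset$ or
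$A\subsetneq B_i$. Let $I_0=\{i\in I:B_i\cap A=\emptyset\}$ and $I_1=I\setminus I_0$.

As $B_i\cap B_j\subseteq A$ for $i\neq j$, the sequence $(B_i)_{i\in I_0}$ is a
$\Delta$-system over $\emptyset$ and $(B_i)_{i\in I_1}$ is a $\Delta$-system over $A$.
Therefore
$$\sum_{i\in I_0}|h(A_i)-h(A)|^2\leq\sum_{i\in I_0}f(B_i)^2\leq\|f\|^2.$$
If $I_1$ has at most one element, the sum over $I_1$ is at most $\|f\|^2$ by Lemma
\ref{basic}(1). If it has two distinct elements $i,j$, then $A=B_i\cap B_j\in\G$. So
$h(A)\geq f(A)$, and
$$\sum_{i\in I_1}|h(A_i)-h(A)|^2\leq\sum_{i\in I_1}|f(B_i)-f(A)|^2\leq\|f\|^2.$$
This proves the estimate for $h$. By Lemma \ref{basic}(2), the function $g=f\wedge h$
is as required.
\end{proof}

For $U\subseteq\A^+$ let
$$X_U=X/\,\overline{\operatorname{span}}\{\delta_A:A\in\A\setminus U\}$$
and let $q_U:X\to X_U$ be the quotient map. The dual $X_U^*$ is isometrically the
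space of all $f\in X^*$ which vanish outside $U$. For $V\subseteq U$ there is a
natural quotient map $X_U\to X_V$. Given
$V_1\subseteq V_2\subseteq\ldots\subseteq\A^+$, by a {\sl thread} we mean a sequence
of vectors $z_n\in X_{V_n}$ such that the natural map sends $z_{n+1}$ to $z_n$ for
every $n$.

\begin{lemma}\label{threads}
If $(z_n)$ is a bounded thread and $\varepsilon>0$, then there is $x\in c_{00}(\A)$
such that $\sup_n\|z_n-q_{V_n}x\|\leq\varepsilon$.
\end{lemma}
\begin{proof}
We may assume that $\|z_n\|\leq1$ for all $n$. The set $W=\bigcup_nX_{V_n}^*$ is a
linear subspace of $X^*$, closed under $\vee$ and $\wedge$. Putting $\Phi(f)=f(z_n)$
for $f\in X_{V_n}^*$ we obtain a linear functional on $W$ of norm at most $1$. For a
finite $\F\subseteq\A$ let $W_\F$ consist of all $f\in W$ which vanish on $\F$.

It is enough to find $\F$ such that the restriction of $\Phi$ to $W_\F$ has norm at
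most $\varepsilon$. Indeed, this restriction then extends to a functional $\Psi$ on $W$
of norm at most $\varepsilon$. As $\Phi-\Psi$ vanishes on $W_\F$, it is the evaluation
at some $x\in\operatorname{span}\{\delta_A:A\in\F\}$, and
$\sup_n\|z_n-q_{V_n}x\|=\|\Psi\|$.

Suppose that there is no such $\F$. Passing to positive or negative parts, for every
finite $\F$ we find $g\in W_\F$ with $g\geq0$, $\|g\|\leq1$ and
$|\Phi(g)|>\varepsilon/2$. Since $W_{\F\cup\F'}\subseteq W_\F\cap W_{\F'}$, one of the
two signs of $\Phi(g)$ is available for all $\F$. Replacing $(z_n)$ by $(-z_n)$ if
necessary, we may assume that it is the positive one.

We construct $h_k\in W$ for $k\geq0$ such that
$$h_k\geq0,\qquad\|h_k\|^2\leq k,\qquad\Phi(h_k)\geq k\varepsilon/4.$$
For large $k$ this contradicts $\|\Phi\|\leq1$. Let $h_0=0$. Given $h_k$, fix $n$ with
$h_k\in X_{V_n}^*$ and choose $x\in c_{00}(\A)$ such that
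$$\|z_n-q_{V_n}x\|\leq\frac{\varepsilon}{4\sqrt{k+1}}.$$
Let $\F$ be the support of $x$ and take $g\in W_\F$ with $g\geq0$, $\|g\|\leq1$ and
$\Phi(g)>\varepsilon/2$. The function $h_k\wedge g$ vanishes on $\F$ and outside
$V_n$, and its norm is at most $\sqrt{k+1}$ by Lemma \ref{basic}(2). Hence
$$|\Phi(h_k\wedge g)|=|(h_k\wedge g)(z_n-q_{V_n}x)|\leq\varepsilon/4.$$
Put $h_{k+1}=h_k\vee g=h_k+g-(h_k\wedge g)$. Then $\|h_{k+1}\|^2\leq k+1$ by Lemma
\ref{basic}(2), and $\Phi(h_{k+1})\geq\Phi(h_k)+\varepsilon/4$.
\end{proof}

\begin{proposition}\label{rnp}
If $\A$ is Noetherian and locally laminar, then $X(\A)$ has the RNP.
\end{proposition}
\begin{proof}
We begin with a reduction to countable families. Any separable subspace of $X(\A)$
lies in the closed span of $\{\delta_B:B\in\B_0\}$ for some countable family
$\B_0\subseteq\A$. Suppose that a countable $\B_k$ is given. For every rational
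combination $x$ of $\{\delta_B:B\in\B_k\}$ and every $j\geq1$, fix a representation of
$x$ as in Definition \ref{space} with the sum of coefficients less than $\|x\|+1/j$.
Let $\B_{k+1}$ consist of $\B_k$ and of all sets, roots included, which occur in the
molecules of these representations. Then $\B=\bigcup_k\B_k$ is countable, and the
norms of $X(\B)$ and $X(\A)$ agree on rational combinations of
$\{\delta_B:B\in\B\}$. So our separable subspace embeds isometrically into $X(\B)$.
As $\B$ is Noetherian and locally laminar, we may assume that $\A$ is countable.

For $A\in\A$ put $U(A)=[A]\setminus\{A\}$. We prove that $X_{U(A)}$ has the RNP for
every $A\in\A$. This is enough because $X_{U(\emptyset)}=X$. Since $\A$ is Noetherian,
we may argue by induction and assume that $X_{U(B)}$ has the RNP for all $B$ in
$U=U(A)$. If $U$ is empty, then $X_U=\{0\}$. Otherwise write $U=\{B_1,B_2,\ldots\}$,
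possibly with repetitions, and put
$$V_n=[B_1]\cup\ldots\cup[B_n]\subseteq U.$$
Let $\pi_n:X_U\to X_{V_n}$ be the natural maps.

\begin{claim}[1]
Each $X_{V_n}$ has the RNP.
\end{claim}
The kernel of the natural map $X_{[B_i]}\to X_{U(B_i)}$ is spanned by the image of
$\delta_{B_i}$. So $X_{[B_i]}$ is isomorphic to $X_{U(B_i)}\oplus\R$ and has the RNP.
Every $f\in X_{V_n}^*$ is the sum of the functions
$$f_i=f\chi_{[B_i]}\prod_{j<i}(1-\chi_{[B_j]}),\qquad i\leq n.$$
By Lemma \ref{basic}(1) we have $f_i\in X_{[B_i]}^*$ and $\|f_i\|\leq2^{i-1}\|f\|$.
It follows that $\|q_{V_n}x\|\leq2^n\max_{i\leq n}\|q_{[B_i]}x\|$ for all $x\in X$.
Thus $X_{V_n}$ embeds isomorphically into $X_{[B_1]}\oplus\ldots\oplus X_{[B_n]}$,
which proves the claim.

\begin{claim}[2]
The formula $|z|=\sup_n\|\pi_nz\|$ defines an equivalent norm on $X_U$, and every
bounded thread is equal to $(\pi_nz)_n$ for a unique $z\in X_U$.
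\end{claim}
Clearly $|z|\leq\|z\|$. Let $z=q_Ux$ with $x\in c_{00}(\A)$, and choose $f\in X_U^*$
with $\|f\|\leq1$ and $f(x)=\|z\|$. Apply Lemma \ref{norming} to $f$ and the support
of $x$. Since $f(B)\neq0$ implies $B\in U$, the resulting $g$ belongs to $X_{V_n}^*$
for some $n$. So $\|z\|=g(x)\leq4|z|$. By density, $\|z\|\leq4|z|$ for all $z\in X_U$.

Hence $z\mapsto(\pi_nz)_n$ is an isomorphic embedding of $X_U$ into the space of
bounded threads with the supremum norm. Its range is closed, and it is dense by Lemma
\ref{threads}. This proves the claim.

\smallskip
Now let $T:L_1[0,1]\to X_U$ be a bounded linear operator. By Claim 1, each $\pi_nT$ is
represented by some $\phi_n:[0,1]\to X_{V_n}$ with $\|\phi_n(t)\|\leq\|T\|$ for all
$t$. By the uniqueness of representing functions, $(\phi_n(t))_n$ is a thread for
almost all $t$. Setting all $\phi_n$ equal to zero on a null set, we may assume that
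this holds for all $t$. By Claim 2 there is a bounded function $\phi:[0,1]\to X_U$
with $\pi_n\phi(t)=\phi_n(t)$ for all $n$ and $t$. For each $z\in X_U$ the function
$$t\mapsto|\phi(t)-z|=\sup_n\|\phi_n(t)-\pi_nz\|$$
is measurable. As $X_U$ is separable, $\phi$ is strongly measurable. Finally, for
$v\in L_1[0,1]$ the vectors $Tv$ and $\int v(t)\phi(t)\,dt$ have the same image under
each $\pi_n$, and so they are equal. Thus $T$ is representable and $X_U$ has the RNP.
\end{proof}

\section{A family of countable sets in ZFC}

This section is devoted to the following two propositions.

\begin{proposition}\label{family}
There are a family $\A$ of countable sets with $|\A|=2^\omega$ and a function
$\rho:\A^+\to\omega_1$, called the rank, such that:
\begin{enumerate}
\item $\A$ is locally laminar.
\item If $A,B\in\A^+$ and $A\subsetneq B$, then $\rho(A)>\rho(B)$. In particular, $\A$
is Noetherian.
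\item If $\xi<\omega_1$ and $\PP\subseteq\A^+$ is a countable collection of pairwise
disjoint sets of ranks greater than $\xi$, then there are uncountably many points
$u\notin\bigcup\PP$ such that $\{u\}\cup\bigcup\PP$ belongs to $\A^+$ and has rank
$\xi$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{flat}
Let $\A$ be as in Proposition \ref{family} and let $N$ be an equivalent norm on
$X(\A)$. There are $r>0$ and an uncountable $\Sp\subseteq\A^+$ such that:
\begin{enumerate}
\item $N(x)=r$ for all $x\in\conv\{\delta_A:A\in\Sp\}$.
\item For each $A\in\Sp$ there is a sequence $(y_n)$ which converges weakly to
$\delta_A$ and satisfies $N(y_n)\to r$ and $\|y_n-\delta_A\|\geq1$ for all $n$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{family}]
The members of $\A^+$ and their ranks are constructed in $\omega_1$ stages. At a stage
$\alpha<\omega_1$ consider all pairs $(\PP,\xi)$, where $\xi<\omega_1$ and $\PP$ is a
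countable, possibly empty, collection of pairwise disjoint sets which were constructed
before the stage $\alpha$ and have ranks greater than $\xi$. For each such pair take a
new point $u=u(\alpha,\PP,\xi)$, using distinct points for distinct triples, and put
$$A_u=\{u\}\cup\bigcup\PP,\qquad\rho(A_u)=\xi,\qquad\PP_u=\PP.$$
All points of $A_u$ other than $u$ come from earlier stages. So $A_u$ determines $u$,
and $\rho$ is well defined. Let $\A$ consist of $\emptyset$ and all the sets $A_u$.

By induction, each $A_u$ is countable and at most $2^\omega$ sets are constructed at
each stage. A pair $(\PP,\xi)$ as in (3) is considered at all sufficiently late stages,
which gives (3). In particular $\A$ contains infinitely many singletons of rank $1$.
Applying (3) to countable collections of them we get $|\A|\geq 2^\omega$, and so
$|\A|=2^\omega$.

By induction on the stage of $u$ we see that $v\in A_u$ implies $A_v\subseteq A_u$.
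Now suppose that $A_v\subsetneq A_u$. Then $v\in A_u\setminus\{u\}$, so $v$ belongs to
some $P\in\PP_u$, and hence $A_v\subseteq P$. Thus
\begin{equation}\label{below}
\text{each member of $\A^+$ properly included in $A_u$ is included in some $P\in\PP_u$.}
\end{equation}
We deduce (1) and (2) from \eqref{below}, again by induction on the stage of $u$. If
$A_v\subseteq P\in\PP_u$, then $\rho(A_v)\geq\rho(P)>\rho(A_u)$, which gives (2). For
(1) it is enough to consider two members of $\A^+$ properly included in $A_u$. If they
are included in distinct elements of $\PP_u$, they are disjoint. If they are included
in the same one, the inductive hypothesis applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
For $\xi<\omega_1$, by a {\sl $\xi$-condition} we mean a pair $p=(\PP,E)$ such that
\begin{itemize}
\item $\PP\subseteq\A^+$ is a nonempty countable collection of pairwise disjoint sets
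of ranks greater than $\xi$,
\item $E$ is a countable subset of $\bigcup\A$ which is disjoint from $\bigcup\PP$.
\end{itemize}
A $\xi$-condition $(\PP',E')$ {\sl extends} $(\PP,E)$ if $\PP\subseteq\PP'$ and
$E\subseteq E'$. The coordinatewise union of a sequence of successive extensions is
again a $\xi$-condition. Moreover, every countable $E\subseteq\bigcup\A$ is the second
coordinate of some $\xi$-condition. Indeed, by Proposition \ref{family}(3) there is a
singleton of rank $\xi+1$ which is disjoint from $E$.

For a $\xi$-condition $p=(\PP,E)$ define
\begin{align*}
\Sp_\xi(p)&=\Big\{A\in\A^+:\rho(A)=\xi,\ \bigcup\PP\subseteq A,\ A\cap E=\emptyset\Big\},\\
m_\xi(p)&=\inf\big\{N(x):x\in\conv\{\delta_A:A\in\Sp_\xi(p)\}\big\}.
\end{align*}
The set $\Sp_\xi(p)$ is uncountable by Proposition \ref{family}(3). The numbers
$m_\xi(p)$ are bounded by $\sup_{A\in\A}N(\delta_A)<\infty$. If $p'$ extends $p$, then
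$\Sp_\xi(p')\subseteq\Sp_\xi(p)$ and so $m_\xi(p')\geq m_\xi(p)$. We call $p$
{\sl stable} if $m_\xi(p')=m_\xi(p)$ for every $\xi$-condition $p'$ extending $p$.

\begin{claim}[1]
Every $\xi$-condition has a stable extension.
\end{claim}
Starting from a given $p^0$, choose $p^{k+1}$ extending $p^k$ so that
$$m_\xi(p^{k+1})\geq\sup\{m_\xi(p'):p'\text{ extends }p^k\}-2^{-k}.$$
Let $p$ be the union of these conditions. If $p'$ extends $p$, then it extends each
$p^k$. So $m_\xi(p')\leq m_\xi(p^{k+1})+2^{-k}\leq m_\xi(p)+2^{-k}$ for all $k$, and
$p$ is stable.

\smallskip
By recursion on $\xi<\omega_1$ choose stable $\xi$-conditions $p_\xi=(\PP_\xi,E_\xi)$
such that, with $P_\xi=\bigcup\PP_\xi$,
\begin{equation}\label{fresh}
\bigcup_{\eta<\xi}(P_\eta\cup E_\eta)\subseteq E_\xi.
\end{equation}
The sets $P_\xi$ are then nonempty and pairwise disjoint. Put $r_\xi=m_\xi(p_\xi)$.

\begin{claim}[2]
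There are $\xi<\omega_1$ and pairwise distinct $\xi_n<\xi$ for $n\in\N$ such that
$r_{\xi_n}\to r_\xi$.
\end{claim}
For each open interval $I$ with rational endpoints let
$H_I=\{\eta<\omega_1:r_\eta\in I\}$. Let $H'_I=H_I$ if $H_I$ is finite, and otherwise
let $H'_I$ be a countably infinite subset of $H_I$. Take $\xi<\omega_1$ above all
elements of all the sets $H'_I$. If $r_\xi\in I$, then $\xi\in H_I\setminus H'_I$, so
$H'_I$ is an infinite subset of $\xi$. The claim follows.

\smallskip
Fix $\xi$ and $(\xi_n)$ as in Claim 2, and put $r=r_\xi$ and $\Sp=\Sp_\xi(p_\xi)$.

\begin{claim}[3]
Item (2) of the proposition holds for $r$ and $\Sp$.
\end{claim}
Let $A\in\Sp$. For each $n$ we have $\rho(A)=\xi>\xi_n$, and $A$ is disjoint from
$P_{\xi_n}\cup E_{\xi_n}$ by \eqref{fresh}. By recursion on $n$ we define
$\xi_n$-conditions $s_n$ and nonempty finite sets $\F_n\subseteq\Sp_{\xi_n}(s_n)$.
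Given $\F_k$ for $k<n$, let $s_n=(\PP_{\xi_n}\cup\{A\},D_n)$, where
$$D_n=E_{\xi_n}\cup\bigcup_{k\neq n}P_{\xi_k}\cup\bigcup_{k<n}\bigcup_{B\in\F_k}(B\setminus A).$$
The set $D_n$ is countable and disjoint from $A$. It is also disjoint from
$P_{\xi_n}$. This is clear for the first two parts of $D_n$. For the third, note that
if $k<n$, then every $B\in\F_k$ is disjoint from $D_k$, and $P_{\xi_n}\subseteq D_k$.
Therefore $s_n$ is a $\xi_n$-condition which extends $p_{\xi_n}$. By stability,
$m_{\xi_n}(s_n)=r_{\xi_n}$. So we can choose a finite
$\F_n\subseteq\Sp_{\xi_n}(s_n)$ and $y_n\in\conv\{\delta_B:B\in\F_n\}$ with
$$r_{\xi_n}\leq N(y_n)\leq r_{\xi_n}+2^{-n}.$$
This completes the recursion and gives $N(y_n)\to r$.

Each $B'\in\F_n$ includes $A\cup P_{\xi_n}$, and so it properly includes $A$. If $k<n$
and $B\in\F_k$, then $B\setminus A\subseteq D_n$, and so $B\cap B'=A$. By Lemma
\ref{weak}, $(y_n)$ converges weakly to $\delta_A$. Finally, for any
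$C\in\PP_{\xi_n}$ we have $\chi_{[C]}(y_n)=1$ and $\chi_{[C]}(\delta_A)=0$. Hence
$\|y_n-\delta_A\|\geq1$, and the claim is proved.

\smallskip
As $N$ is weakly lower semicontinuous, Claim 3 gives $N(\delta_A)\leq r$ for all
$A\in\Sp$. In particular $r>0$, and $N\leq r$ on $\conv\{\delta_A:A\in\Sp\}$. But
$r=m_\xi(p_\xi)$ is the infimum of $N$ on this convex set. This proves (1).
\end{proof}

\section{The tree spaces of R. Haydon}

For a tree $T$, the space $C_0(T)$ studied in \cite{haydon90, haydon99} is the closed
span, in the supremum norm, of the characteristic functions of the sets
$(0,t]=\{s\in T:s\leq t\}$. Haydon proved that it has no strictly convex renorming when
$T$ is the full uncountably branching tree of height $\omega_1$. The sets $(0,t]$
together with $\emptyset$ form a locally laminar family $\A_T$. In Haydon's argument
the nodes of $T$ serve both as the conditions and as the indices of the vectors. So the
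countable closure of the ordering of conditions produces infinite increasing chains in
$\A_T$. The next observation shows that passing from the supremum norm to the norm of
$X(\A_T)$ does not give the RNP for this tree.

\begin{proposition}\label{notrnp}
Let $\A$ be a family and let $\B\subseteq\A$ be nonempty. Suppose that for every
$B\in\B$ there is an infinite $\Delta$-system over $B$ consisting of members of $\B$.
Then $X(\A)$ fails the RNP.
\end{proposition}
\begin{proof}
The bounded set $\{\delta_B:B\in\B\}$ is $1$-separated by Lemma \ref{basic}(3), and it
has no weakly isolated point by Lemma \ref{weak}. So all its nonempty open slices have
diameter at least $1$. In a space with the RNP, every nonempty bounded set has
nonempty open slices of arbitrarily small diameter (\cite[Chapter V]{DU}).
\end{proof}

In Section 3 the two roles are separated. The sets $\bigcup\PP$ coming from the
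conditions do form infinite increasing chains. But such a set is not in $\A$ as soon
as $\PP$ has two elements, because no member of $\A$ properly included in $A_u$
contains $u$. These unions cannot be added to the family. If we added all finite
disjoint unions of members of $\A$, the new family would contain all finite subsets of
an infinite set, and Proposition \ref{notrnp} would apply. Nevertheless, each
$\bigcup\PP$ is the root of an uncountable $\Delta$-system of members of $\A$, by
Proposition \ref{family}(3). Our last proposition shows that such systems do not
restore the missing vectors as weak cluster points.

\begin{proposition}\label{ellone}
Let $\A$ be a locally laminar family and let $(B_n)_{n\in\N}\subseteq\A$ be a
$\Delta$-system over a set $R\notin\A$. Then for every finitely supported sequence of
reals $(a_n)$ we have
$$\frac12\sum_n|a_n|\leq\Big\|\sum_na_n\delta_{B_n}\Big\|\leq\sum_n|a_n|.$$
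\end{proposition}
\begin{proof}
Only the first inequality needs a proof. For $I\subseteq\N$ let $f_I$ be the
characteristic function of $\bigcup_{n\in I}[B_n]$. The sets $B_n$ are pairwise
incomparable, so $f_I(B_n)=1$ if and only if $n\in I$. Considering $I=\{n:a_n>0\}$ and
$I=\{n:a_n<0\}$, we see that it suffices to prove $\|f_I\|\leq1$.

Let $(A_i)\subseteq\A$ be a finite $\Delta$-system over $A\in\A$. If $f_I(A)=1$, then
$f_I(A_i)=1$ for all $i$. So assume that $f_I(A)=0$. We show that $f_I(A_i)=1$ for at
most one $i$. Otherwise there are $i\neq j$ and $n,k\in I$ with $B_n\subseteq A_i$ and
$B_k\subseteq A_j$. Neither $B_n$ nor $B_k$ is included in $A$, while
$B_n\cap B_k\subseteq A$. Hence $n\neq k$ and $R\subseteq A$. As $R\notin\A$, the set
$R$ is nonempty, so $B_n$ and $B_k$ both meet $A$. By local laminarity they both
include $A$. Thus $R=A\in\A$, a contradiction.
\end{proof}

\bibliographystyle{amsalpha}

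\begin{thebibliography}{99}

\bibitem{bourgain} J. Bourgain,
\emph{$\ell^\infty/c_0$ has no equivalent strictly convex norm}.
Proc. Amer. Math. Soc. 78 (1980), 225--226.

\bibitem{CK} L. Candido, P. Koszmider,
\emph{On complemented copies of $c_0(\omega_1)$ in $C(K^n)$ spaces}.
Studia Math. 233 (2016), 209--226.

\bibitem{DGL} W. Davis, N. Ghoussoub, J. Lindenstrauss,
\emph{A lattice renorming theorem and applications to vector-valued processes}.
Trans. Amer. Math. Soc. 263 (1981), 531--540.

\bibitem{day} M. Day,
\emph{Strict convexity and smoothness of normed spaces}.
Trans. Amer. Math. Soc. 78 (1955), 516--528.

\bibitem{DGZ} R. Deville, G. Godefroy, V. Zizler,
\emph{Smoothness and Renormings in Banach Spaces}.
Pitman Monographs and Surveys in Pure and Applied Mathematics 64, Longman, Harlow, 1993.

\bibitem{DU} J. Diestel, J. Uhl,
\emph{Vector Measures}.
Mathematical Surveys 15, Amer. Math. Soc., Providence, RI, 1977.

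\bibitem{FG} M. Fabian, G. Godefroy,
\emph{The dual of every Asplund space admits a projectional resolution of the identity}.
Studia Math. 91 (1988), 141--151.

\bibitem{haydon90} R. Haydon,
\emph{A counterexample to several questions about scattered compact spaces}.
Bull. London Math. Soc. 22 (1990), 261--268.

\bibitem{haydon99} R. Haydon,
\emph{Trees in renorming theory}.
Proc. London Math. Soc. (3) 78 (1999), 541--584.

\bibitem{james} R. James,
\emph{A separable somewhat reflexive Banach space with nonseparable dual}.
Bull. Amer. Math. Soc. 80 (1974), 738--743.

\bibitem{kalton} N. Kalton,
\emph{Spaces of Lipschitz and H\"older functions and their applications}.
Collect. Math. 55 (2004), 171--217.

\bibitem{KZ} P. Koszmider, P. Zieli\'nski,
\emph{Complementation and decompositions in some weakly Lindel\"of Banach spaces}.
J. Math. Anal. Appl. 376 (2011), 329--341.

\bibitem{lancien} G. Lancien,
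\emph{Dentability indices and locally uniformly convex renormings}.
Rocky Mountain J. Math. 23 (1993), 635--647.

\bibitem{MSZ} T. Manev, D. Sobota, L. Zdomskyy,
\emph{A small Banach space $C(K)$ without nice renormings}.
Preprint (2026), arXiv:2606.13294.

\bibitem{MOTV} A. Molt\'o, J. Orihuela, S. Troyanski, M. Valdivia,
\emph{A Nonlinear Transfer Technique for Renorming}.
Lecture Notes in Mathematics 1951, Springer, Berlin, 2009.

\bibitem{phelps} R. Phelps,
\emph{Dentability and extreme points in Banach spaces}.
J. Funct. Anal. 17 (1974), 78--90.

\bibitem{PY} A. Plichko, D. Yost,
\emph{The Radon-Nikod\'ym property does not imply the separable complementation property}.
J. Funct. Anal. 180 (2001), 481--487.

\bibitem{troyanski} S. Troyanski,
\emph{On a property of the norm which is close to local uniform rotundity}.
Math. Ann. 271 (1985), 305--313.

\end{thebibliography}

\end{document}
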